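\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
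\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\St}{{\rm St}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Global $F$-regularity of moduli spaces]{Global $F$-regularity of moduli spaces of principal bundles in good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected group over an algebraically closed field of good characteristic $p>0$. We show that the moduli spaces of semistable parabolic $G$-bundles on an arbitrary smooth projective curve are globally $F$-regular. The same holds for bundles with more general decorations at finitely many points. In particular, the moduli spaces of generalized parabolic sheaves with a fixed determinant, which Sun and Zhou proved to be of globally $F$-regular type, are globally $F$-regular in every positive characteristic. The splittings are constructed on zastava spaces, from solutions of Bethe equations on the curve.
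\end{abstract}
\keywords{Globally $F$-regular varieties, principal bundles, parabolic sheaves, zastava spaces, opers}
\subjclass{14H60, 14D20, 14G17}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. Following Smith \cite{Sm}, a normal variety $X$ over $k$ is \emph{globally $F$-regular} if, for each effective divisor $D$, the map $\sO_X\to F^e_*\sO_X(D)$ splits for some $e>0$. Such a variety is in particular $F$-split. Schubert varieties \cite{LRT} and projective embeddings of reductive groups \cite{BT} are basic examples.

The study of these properties for moduli of bundles began with Mehta and Ramadas \cite{MR}. They showed that moduli spaces of parabolic bundles of rank two on a generic curve are $F$-split when $p\ge5$, and they conjectured that, with a fixed determinant, every curve will do. Sun and Zhou \cite{SZ1} extended the conjecture to global $F$-regularity in any rank, and proved its analogue in characteristic zero. Their main result says that the moduli spaces $\sU^L_{C,\omega}$ of parabolic bundles and $\sP^L_\omega$ of generalized parabolic sheaves (GPS) with determinant $L$ are of globally $F$-regular \emph{type}. This is a statement about reductions modulo an unspecified set of primes, which depends on the curve and on the parabolic data $\omega$.

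Later, Wang and Wen \cite{WW} proved the same statement for parabolic symplectic and orthogonal bundles. Zhang and Zhou \cite{ZZ} showed that complex moduli spaces of parabolic $G$-bundles are of Fano type for classical $G$ and genus at least three. In a fixed characteristic, Sun and Zhou \cite{SZ2} proved $F$-splitting for parabolic bundles of rank $r$ when $p>3r$ and the pointed curve is generic.

In this article we work in a fixed characteristic, on any curve, and with any simple group. Recall that every prime is \emph{good} in type $A$, and that the good primes are $p\ge3$ in types $B,C,D$, $p\ge5$ in types $G_2,F_4,E_6,E_7$, and $p\ge7$ in type $E_8$. Moduli spaces are always assumed to be nonempty. Our first main result is

\begin{thm}[See Theorem \ref{thm:G}]\label{thm1.1}
Let $G$ be simple and simply connected, and let $p$ be good for $G$. For any smooth projective curve $C$ and any parabolic data $\omega$, the moduli space $M_{G,\omega}$ of semistable parabolic $G$-bundles on $C$ is globally $F$-regular.
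\end{thm}

The set of parabolic points may be empty, and $C$ need not be ordinary. The second result gives both main theorems of \cite{SZ1} for each prime and each curve.

\begin{thm}[See Theorem \ref{thm:G} and Theorem \ref{thm:GPS}]\label{thm1.2}
The moduli spaces $\sU^L_{C,\omega}$ and $\sP^L_\omega$ are globally $F$-regular in every characteristic $p>0$.
\end{thm}

Both are special cases of Theorem \ref{thm:main}, where flags are replaced by points of any globally $F$-regular projective variety with a canonical splitting. By \cite[\S4]{Sm} and \cite[Theorem 1.1]{SS}, we obtain

\begin{cor}
Any projective moduli space $M$ as in Theorem \ref{thm1.1} or Theorem \ref{thm1.2} is Cohen--Macaulay and log Fano, and $H^i(M,\sL)=0$ for all $i>0$ and all nef line bundles $\sL$.
\end{cor}

We prove nothing for bad primes. See Remark \ref{rmk:bad} for an obstruction to our method.

The proof in \cite{SZ1} rests on a theorem about Fano varieties which needs $p\gg0$, and the proofs in \cite{MR,SZ2} degenerate the curve. Our idea is to use instead the zastava space $Z$ of $G$-bundles with two Borel reductions (cf. \cite{BFGM}). It is generically a toric fibration over a product of symmetric powers of $C$, so a Frobenius splitting of $C$ would give one of $Z$. In genus at least two, $C$ has only rational splittings. We show that there are rational splittings $\phi_1,\dots,\phi_\ell$ of $C$ whose zeros and poles are arranged according to the Cartan matrix (Theorem \ref{thm:bethe}). This is the only place where $p$ has to be good: we use that the subregular singularity of the nilpotent cone is a quotient singularity. The $\phi_i$ give a rational splitting of $Z$, whose poles can be cancelled by an explicit function. A residue computation shows that the function can be chosen so that the trace remains nonzero (Proposition \ref{prop:trace}).

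Several ingredients come from earlier work. The conditions on the $\phi_i$ are a form of the Bethe equations. For their relation with Miura opers see Frenkel \cite{Fr}, and for versions on $\mathbb P^1$ modulo $p$ see \cite{Va,Wa}. Opers with nilpotent $p$-curvature go back to Mochizuki \cite{Mo}. The coordinates on $Z$ are those of \cite{FKMM}, and our functions $\theta,\theta^-$ are versions of the monopole operators of \cite{BFN}. Frobenius splittings of spaces of quasi-maps from $\mathbb P^1$ were constructed by Kato \cite{Ka}, by another method. The descent to the moduli space follows the pattern of \cite{SZ1}.

The article is organized as follows. Section 2 collects facts on global $F$-regularity. In Section 3 we solve the Bethe equations, and in Section 4 we carry out the residue computation. Section 5 constructs $Z$ and its splittings. Theorem \ref{thm1.1} and Theorem \ref{thm1.2} are proved in Section 6.

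\section{Globally $F$-regular varieties}

Our references for this section are \cite{BK} and \cite{SS}. For a smooth variety $X$ with canonical bundle $K_X$, let $F:X\to X'$, $x\mapsto x'$, be the relative Frobenius. The Cartier operator is the Grothendieck trace of $F$, and it gives a map
$$\Tr:F_*K_X^{1-p}\to\sO_{X'}.$$
On a curve with coordinate $z$, putting $\zeta=z^p$, we have
$$\Tr\Big(\sum a_nz^n\,dz^{1-p}\Big)=\sum a_{pn+p-1}\zeta^n .$$
Thus the kernel of $\Tr$ consists of the derivatives. The map $\Tr$ extends to rational sections, and it is compatible with products and \'etale morphisms. A \emph{splitting} is a regular section $\sigma$ of $K_X^{1-p}$ with $\Tr\sigma=1$. If $\sigma$ vanishes on $D$, then $\sO_X\to F_*\sO_X(D)$ splits. For normal varieties one works on the smooth locus.

\begin{lem}\label{lem:gfr}
Let $X$ and $M$ be normal varieties.
\begin{itemize}
\item[(1)] If $\sO_X\to F^e_*\sO_X(D)$ splits and $X\setminus D$ is globally $F$-regular, then so is $X$.
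\item[(2)] Smooth affine varieties are globally $F$-regular. So are open subsets and products of globally $F$-regular varieties.
\item[(3)] If $X$ is globally $F$-regular and $f:X\to M$ is a morphism such that $\sO_M\to f_*\sO_X$ splits, then $M$ is globally $F$-regular.
\end{itemize}
\end{lem}

\begin{proof}
Statement (1) is \cite[Theorem 3.9]{SS}, and (3) is \cite[Lemma 2.3]{SZ1}. In (2), only the case of products is not standard. It follows from (1), on choosing in each factor a divisor whose complement lies in a smooth affine open set.
\end{proof}

\begin{nota}\label{nota:G}
From now on $G$ is a connected reductive group whose derived group $G_0$ is simple and simply connected, of rank $\ell$. The cases of interest are $G=G_0$ and $G={\rm GL}_r$. We write $\alpha_i$ and $\varpi_i$ for the simple roots and fundamental weights, and
$$c_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle .$$
Let $\St$ be the Steinberg module of $G_0$, of highest weight $(p-1)\sum\varpi_i$.
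\end{nota}

\begin{defn}
Let $I$ be a finite set. A projective $G^I$-variety $Y$ is \emph{admissible} if it is globally $F$-regular and has a splitting which is canonical for $G_0^I$ in the sense of Mathieu \cite[\S4.1]{BK}.
\end{defn}

Flag varieties are admissible, by \cite{LRT} and \cite[\S4.1]{BK}. So are normal projective $G\times G$-equivariant embeddings of $G$, by \cite{BT} and \cite[\S6.2]{BK}. A splitting which is canonical for a group is canonical for its standard Levi subgroups. Hence ${\rm Grass}_r(k^r\oplus k^r)$ is admissible for ${\rm GL}_r\times{\rm GL}_r$. External products of admissible varieties are admissible.

\begin{lem}\label{lem:St}
If $Y$ is admissible, there is a $G^I$-equivariant map
$$\tau:(\St^*\otimes\St)^{\boxtimes I}\to H^0(Y^{\rm sm},K_Y^{1-p})$$
such that $\Tr\circ\,\tau$ is the natural pairing.
\end{lem}

\begin{proof}
By \cite[Lemma 4.1.6]{BK}, a canonical splitting lies in the image of a map from $\St^{\boxtimes I}\otimes(\text{highest weight line})$ which is equivariant for a Borel subgroup. Since $\St\cong\St^*$ is a Weyl module, this map extends to a $G_0^I$-map $\tau$. Then $\Tr\circ\,\tau$ is a nonzero invariant form, so it is the natural pairing after scaling. Finally, project onto the invariants of the connected centre of $G^I$.
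\end{proof}

\section{Bethe equations on a curve}

In Sections 3--5, $C$ is a connected smooth projective curve, $K=K_C$, and $S\subset C$ is a finite set.

\begin{defn}\label{defn:bethe}
A \emph{Bethe datum} for $(C,S)$ consists of pairwise disjoint reduced effective divisors $P_1,\dots,P_\ell$ and rational sections $\phi_1,\dots,\phi_\ell$ of $K^{1-p}$ such that
$$\Tr\phi_i=1,\qquad \dv\phi_i=S_i-\sum_jc_{ij}P_j,$$
where each divisor $S_i$ satisfies $S_i\ge(p-1)S$ and is disjoint from all the $P_j$.
\end{defn}

Thus $\phi_i$ has double poles along $P_i$. The regularity of $\Tr\phi_i$ means that these poles have no residue. These are the Bethe equations.

\begin{thm}\label{thm:bethe}
If $p$ is good for $G$, every $(C,S)$ has a Bethe datum.
\end{thm}

Let $\check G$ be the simply connected group whose simple roots $\beta_i$ satisfy $\langle\beta_i,\beta_j^\vee\rangle=c_{ij}$. In this section only, $\fg$ is its Lie algebra, $B$ and $B^-$ are opposite Borel subgroups of $\check G$, and $N,N^-$ are their unipotent radicals. Let $\fg=\bigoplus\fg_d$ be the grading by height, $e_i\in\fg_1$ the simple root vectors, and $\sN\subset\fg$ the nilpotent cone.

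Attached to $\check G$ is the finite group $\Gamma\subset{\rm SL}_2$ of its subregular singularity. Its order is
$$\begin{array}{c|cccccccc}
\check G&A_n&B_n&C_n&D_n&G_2&F_4,E_6&E_7&E_8\\ \hline
|\Gamma|&n+1&2n&4(n-1)&4(n-2)&8&24&48&120
\end{array}$$
A Bethe datum for a Dynkin diagram gives one for any subdiagram, by moving the omitted $P_j$ into the $S_i$. After enlarging the diagram in the classical cases, we may therefore assume that $p$ is very good and does not divide $|\Gamma|$. Then the following facts hold.

\begin{itemize}
\item[(a)] If all $u_i\neq0$, then ${\rm ad}(\sum u_ie_i):\fg_d\to\fg_{d+1}$ is surjective for $d\ge0$ \cite{Sp}. An element $A\in\fn$ is regular if and only if all its $e_i$-components are nonzero, and then $[A,\fb]=\fn$.
\item[(b)] The Springer resolution is an isomorphism over the regular locus $\sN^{\rm reg}$ \cite{Ja}. We write $\fb_A\supset\fn_A$ for the Borel subalgebra containing $A\in\sN^{\rm reg}$ and its nilradical.
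\item[(c)] A general element of $\sum_{j\ne i}e_j+\fg_{\ge2}$ is subregular. Through a subregular $x$ there is a slice $X\subset\sN$ such that $\check G\times X\to\sN$ is smooth, $X\setminus\{x\}\subset\sN^{\rm reg}$, and $(X,x)$ is a rational double point of the type of $\Gamma$ (\cite[\S\S5--6]{Sl}, see also \cite{SB}). By \cite{Ar}, its completion is $\widehat{\mathbb A}^2/\Gamma$, where $\Gamma$ acts freely outside the origin.
\end{itemize}

Let $\partial=d/dz$. For a connection $\nabla=\partial+a$ we put $\nabla^g=g^{-1}\nabla g$. We call $\nabla$ an \emph{oper} if $a\equiv\sum u_ie_i$ modulo $\fg_{\le0}$, with all $u_i$ invertible. Let $\sY$ be the scheme whose $R$-points are the triples
$$\zeta\in R,\qquad A\in\sN(R),\qquad n\in N\big(R[z]/(z^p-\zeta)\big)$$
such that $(\partial+z^{p-1}A)^n$ is an oper. Let $\widetilde\sY=\Spec\sO_\sY[z]/(z^p-\zeta)$. The coefficients $u_i$ of the oper are units on $\widetilde\sY$.

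Where $A$ is regular, (b) allows us to write $A=\Ad(h)A_1$ locally on $\sY$, with $A_1\in\fn$. Note that $\partial h=0$. The \emph{position} of a point of $\widetilde\sY$ is the element $v$ of the Weyl group with $n^{-1}h\in B^-vB$.

\begin{lem}\label{lem:Y}
The morphism $\sY\to\mathbb A^1\times\sN$ is smooth. In each fibre of $(z,A):\widetilde\sY\to\mathbb A^1\times\sN$ with $A$ regular, the points whose position has length at least two form a subset of codimension at least two.
\end{lem}

\begin{proof}
Fix a geometric point $(z_0,A,n)$. Let $t=z-z_0$, $\mathbb J=k[t]/t^p$, and $\nabla=\partial+z^{p-1}{\rm ad}A$. Put $V_d=\Ad(n)\fg_{\le d}(\mathbb J)$, and let $\bar V_d\subset\fg$ be its value at $t=0$. By (a),
\begin{equation}\label{3.1}
V_{d+1}=V_d+\nabla V_d\qquad(d\ge0).
\end{equation}
The derivative of the equations of $\sY$ with respect to $n$ is
$$\nabla:\fg(\mathbb J)/V_0\to\fg(\mathbb J)/V_1.$$
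It is surjective by \eqref{3.1}, which proves smoothness.

Let $A$ be regular. The normal space to the Bruhat cell of our point is $\fg/\mathfrak s$, where $\mathfrak s=\fb_A+\bar V_0$. We must show that, if $v$ has length at least two, the values at $t=0$ of the solutions $X$ of $\nabla X\in V_1$ span at least two dimensions in $\fg/\mathfrak s$.

We have $\mathbb J=\partial\mathbb J\oplus kt^{p-1}$. By induction on height, a gauge transformation which is trivial at $t=0$ brings $\nabla$ to the form $\partial+t^{p-1}{\rm ad}A'$, with $A'\in\fn_A$ constant and regular. The identity $t^d\nabla X=\nabla(t^dX)-d\,t^{d-1}X$ and \eqref{3.1} give, by induction on $d\ge1$,
$$t^{d-1}V_d\subset V_1+\nabla(t\,\fg(\mathbb J)).$$
Take $d=p$. It follows that each element of
$$\mathfrak x=\{X_0\in\fg\mid [A',X_0]\in\bar V_p\}$$
is the value of a solution. Clearly $\dim\mathfrak x\ge\dim\bar V_p$. By (a), the image of ${\rm ad}A':\mathfrak s\to\fg/\bar V_p$ contains $(\fn_A+\bar V_p)/\bar V_p=(\fb_A+\bar V_p)/\bar V_p$. The kernel of this map is $\mathfrak x\cap\mathfrak s$. Therefore
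$$\dim\mathfrak x/(\mathfrak x\cap\mathfrak s)\ \ge\ \dim(\fb_A+\bar V_p)-\dim\mathfrak s .$$
The right side is the number of roots $\beta>0$ of height at most $p$ with $v^{-1}\beta<0$. If a reduced word for $v$ begins with $s_is_j$, then $\beta_i$ and $s_i\beta_j$ are two such roots, because $1-c_{ji}\le p$ for good $p$.
\end{proof}

Let $\Delta_j$ be the principal minors of $\check G$. They are the reduced equations of the closures of $B^-s_jB$. Where $A$ is regular, put $\tau_j=\Delta_j(n^{-1}h)$ and
\begin{equation}\label{3.2}
\varphi_i=\frac{u_i}{A_{1,i}}\prod_j\tau_j^{-c_{ij}},
\end{equation}
where $A_{1,i}$ is the $e_i$-component of $A_1$. This rational function does not depend on the choice of $h$.

\begin{lem}\label{lem:miura}
We have $\Tr(\varphi_i\,dz^{1-p})=1$, the trace being taken relative to $\sY$. At points of position $s_j$, the function $\partial\tau_j$ is invertible.
\end{lem}

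\begin{proof}
Where the position is $1$, write $h^{-1}n=n_1tn_-$ with $n_1\in N$, $n_-\in N^-$ and $t=\prod\beta_j^\vee(\tau_j^{-1})$. Computing the $e_i$-component of $(\partial+z^{p-1}A)^{hn_1}$ in two ways gives
$$z^{p-1}A_{1,i}+\partial n_{1,i}=\beta_i(t)u_i .$$
Hence $\varphi_i=z^{p-1}+\partial(n_{1,i}/A_{1,i})$, which has trace $1$.

Modulo $\Ad(n^{-1})\fb_A$, the element $n^{-1}\partial n$ is equal to the matrix of the oper. In position $s_j$, its component normal to the Bruhat cell is therefore a nonzero multiple of $u_j$. This proves the second claim.
\end{proof}

\begin{lem}\label{lem:cover}
Let $x\in\sum_{j\neq i}e_j+\fg_{\ge2}$ be subregular, and let $c$ be a positive multiple of $|\Gamma|$. There are a power series ring over $k$, with spectrum $W$, and a morphism $W\to\sN$ such that
\begin{itemize}
\item[(1)] the preimage of $\sN\setminus\sN^{\rm reg}$ has codimension two;
\item[(2)] the morphism $\Spec k[[\zeta,y]]\to\sN$, $(\zeta,y)\mapsto x+\zeta^ce_i+y$, where $y\in\fg_{\ge2}$, lifts to $W$.
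\end{itemize}
\end{lem}

\begin{proof}
Let $W$ be the completion of $\check G\times\mathbb A^2$ at $(1,0)$, mapped to $\sN$ through $\check G\times X$ as in (c). Then (1) is clear. The map $(s,y)\mapsto x+se_i+y$ lifts formally to $\check G\times X$. For $s\ne0$ its values are regular, so it defines a $\Gamma$-torsor over $k[[s,y]][1/s]$. Since $p\nmid|\Gamma|$, Abhyankar's lemma shows that the torsor becomes trivial on putting $s=\zeta^c$. The resulting lift to $\widehat{\mathbb A}^2$ extends across $\zeta=0$ by normality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bethe}]
We first choose sections of trace $1$ with poles of high order, and then deform them.

\emph{Step 1. The initial sections.} Let $c=(\ell+1)|\Gamma|$. Choose disjoint subsets $\Sigma_1,\dots,\Sigma_\ell$ of $C\setminus S$ of the same large cardinality, with union $\Sigma$. Let $\sK$ be the kernel of the surjection $\Tr:F_*\big(K^{1-p}(-(p-1)S)\big)\to\sO_{C'}$, and let $\sK_j=\sK(c\Sigma_j')$. Since $c>\ell$, we have
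\begin{equation}\label{3.3}
H^1(C',\sK_j(-\Sigma'))=0 .
\end{equation}
So there are sections $\phi_j^0$ of $K^{1-p}(pc\Sigma_j-(p-1)S)$ with $\Tr\phi^0_j=1$. We choose them general.

Let $t\in\Sigma_i$, and let $z$ be a coordinate at $t$. We trivialize $K$ by $dz$. Put $u_i=\zeta^c\phi_i^0$, and $u_j=\phi_j^0$ for $j\neq i$. By \eqref{3.3}, the classes of the $u_j$ modulo $z^p$ are general, subject only to the values of their coefficients of $z^{p-1}$. In particular the $u_j$ are units. Since $k[[z]]=\partial k[[z]]\oplus z^{p-1}k[[\zeta]]$, induction on height gives
\begin{equation}\label{3.4}
\partial+\sum u_je_j=(\partial+z^{p-1}A^0)^{n^0},\qquad
A^0\in\zeta^ce_i+\sum_{j\neq i}e_j+\fg_{\ge2}[[\zeta]],
\end{equation}
for some $n^0\in N(k[[z]])$.

We claim that $x=A^0(0)$ is subregular. Up to sign and conjugation, $x$ is the $p$-curvature of \eqref{3.4} at $z=0$. So subregularity is an open condition on the classes of the $u_j$ modulo $z^p$. The part of $\sY$ over $\{0\}\times(\sum_{j\neq i}e_j+\fg_{\ge2})$ is nonempty, and all its opers have the form $\partial+\sum u_je_j$ with the required coefficients of $z^{p-1}$. By Lemma \ref{lem:Y} it dominates this affine space. By (c) the open condition is nonempty, and the claim follows.

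\emph{Step 2. The local families.} Take $W$ as in Lemma \ref{lem:cover}. Then $(\zeta,A^0,n^0)$ lifts to a $k[[\zeta]]$-point of $\sY\times_\sN W$. By Lemma \ref{lem:Y}, the completed local ring of this scheme has the form $k[[\zeta,a]]$, with $a=(a_1,\dots,a_d)$, and we may assume that our point is $a=0$. The functions \eqref{3.2} are rational functions on $\Spec k[[z,a]]$. They are invertible at the generic point of $a=0$, and they restrict to $\phi_j^0$ there. By Lemma \ref{lem:miura},
$$\varphi_j(z,a)\in z^{p-1}+\partial k((z))[[a]] .$$
Their linear terms in $a$ define a $k[[\zeta]]$-linear map
$$\delta_t:k[[\zeta]]^d\to\big(\partial k((z))\big)^\ell .$$

The image of $\delta_t$ contains the completed stalk of $\bigoplus\sK_j$. Indeed, if $\dot\phi$ lies in this stalk, we can apply \eqref{3.4} over $k[\epsilon]/\epsilon^2$ to $\phi^0+\epsilon\dot\phi$. This changes only $n^0$ and the $\fg_{\ge2}$-component of $A^0$. By Lemma \ref{lem:cover}(2), the deformation lifts to $\sY\times_\sN W$.

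\emph{Step 3. Gluing.} By Step 2 and \eqref{3.3}, the map
\begin{equation}\label{3.5}
H^0(C'\setminus\Sigma',\sK)^\ell\oplus\bigoplus_{t\in\Sigma}\zeta k[[\zeta]]^d\longrightarrow\bigoplus_{t\in\Sigma}\big(\partial k((z))\big)^\ell
\end{equation}
is surjective. Let $(R,\fm)$ be the power series ring in $d$ variables $\epsilon_t=(\epsilon_{t,1},\dots,\epsilon_{t,d})$ for each $t\in\Sigma$. We look for
$$a_t\in\epsilon_t+\zeta\,\fm R[[\zeta]]^d,\qquad \phi_j\in\phi_j^0+\fm\,\widehat\otimes\, H^0(C'\setminus\Sigma',\sK)$$
such that $\phi_j=\varphi_j(z,a_t)$ in $k((z))\widehat\otimes R$ for all $t$ and $j$. At each order in $\fm$, the error lies in the target of \eqref{3.5}, and the corrections enter through \eqref{3.5}. So a solution exists.

The map $k[[z,a]]\to R[[z]]$, $a\mapsto a_t$, is flat and commutes with $\partial$. By Lemma \ref{lem:Y} and Lemma \ref{lem:cover}(1), outside a closed subset of codimension at least two in $\Spec R[[z]]$, the element $A$ is regular and the position has length at most one. This closed subset meets $\Spec k[[z]]$ only in the closed point. It is thus finite over $R$, and for dimension reasons it does not dominate $\Spec R$.

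Let $h_j$ be the Weierstrass polynomial defining the closure of $\{\tau_j=0\}$. By \eqref{3.2} and normality, $\varphi_i(z,a_t)\prod h_j^{c_{ij}}$ is a unit of $R[[z]]$ for every $i$. As $t$ runs through $\Sigma$, the $h_j$ define relative effective divisors $P_j$ on $C_R$. Then $\phi_i$ is a formal section of $K^{1-p}(\sum c_{ij}P_j-(p-1)S)$, hence an algebraic one. It has trace $1$, and as a section of this bundle it does not vanish on the $P_j$. Over the generic point of $R$ the $P_j$ are disjoint, and they are \'etale by Lemma \ref{lem:miura}. We have found a Bethe datum over an extension of $k$. Spreading it out and specializing gives one over $k$.
\end{proof}

\begin{rmk}\label{rmk:bad}
Theorem \ref{thm:bethe} needs a hypothesis on $p$. A section of trace $1$ cannot vanish to order $p$, so $P_j=0$ if $-c_{ij}\ge p$ for some $i$. On the other hand, comparing degrees shows that $P_j\ne0$ when $\deg K+|S|>0$. In this range there is no Bethe datum in types $B,C,F_4$ for $p=2$, or in type $G_2$ for $p\le3$.
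\end{rmk}

\section{A residue computation}

Fix a Bethe datum. Let $b_1,\dots,b_m$ be the points of $\sum P_i$, with $b_\nu\in P_{i(\nu)}$, and put $b=(b_1,\dots,b_m)\in C^m$.

\begin{nota}
For positive integers $n_1,\dots,n_\ell$, let
$$\sC=\prod C^{(n_i)}\longrightarrow J=\prod\Pic^{n_i}(C).$$
Let $L_i$ be universal line bundles on $C\times J$. A point of $\sC$ is a tuple of divisors $D_i$, defined by sections $Q_i$ of $L_i$. Put $D=\sum D_i$ and
$$L^{\alpha_j}=\bigotimes_iL_i^{c_{ij}},\qquad Q^{\alpha_j}=\prod_iQ_i^{c_{ij}} .$$
We abbreviate $\alpha_{i(\nu)}$ to $\alpha(\nu)$. We always assume that all $\deg L^{\alpha_j}$ are large. Then the $n_i$ are large, and the fibres of $\sC\to J$ are products of projective spaces.

Suppose that $D$ is reduced. For $w\in D_j$, let $q_w\in(K^2\otimes L^{\alpha_j})^{-1}_w$ be the leading coefficient of $Q^{-\alpha_j}$ at its double pole $w$. A \emph{selection} is a tuple $\mathbf w=(w_1,\dots,w_m)$ of distinct points with $w_\nu\in D_{i(\nu)}$.
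\end{nota}

The product $\Phi=\prod_i\prod_{w\in D_i}\phi_i(w)$ on $\prod C^{n_i}$ descends to a rational section of $K_\sC^{1-p}$ with trace $1$. Trivialize the lines $L_i|_{b_\nu}$ over $k(J)$. A section $A$ of $\boxtimes_\nu(K^2\otimes L^{\alpha(\nu)})$ on $C^m_{k(J)}$ then defines a rational function on $\sC$,
\begin{equation}\label{4.1}
R_A=\prod_\nu Q^{\alpha(\nu)}(b_\nu)\cdot\sum_{\mathbf w}A(\mathbf w)\prod_\nu q_{w_\nu},
\end{equation}
where the sum is over all selections.

\begin{prop}\label{prop:trace}
Let $E_0\subset C^m$ be an effective divisor not containing $b$. If all $\deg L^{\alpha_j}$ are large enough, there is a section $A$ vanishing on $E_0$ such that $\Tr(R_A\Phi)\ne0$.
\end{prop}

\begin{proof}
\emph{Step 1. Moving the poles.} Let $\sH$ be the scheme of pairs $(z,\eta)\in C^m\times\Pic^0(C')^\ell$ such that
\begin{equation}\label{4.2}
F^*\eta_i\cong\sO\Big(\sum_\nu c_{i,i(\nu)}(b_\nu-z_\nu)\Big)\qquad(1\le i\le\ell).
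\end{equation}
The projection $\pi:\sH\to C^m$ is a base change of the isogeny $F^*$. So $\pi$ is finite and flat, and $\sH$ is a projective local complete intersection of dimension $m$. We twist the universal bundles $\eta_i$ by line bundles from $\sH$ so that \eqref{4.2} holds on $C\times\sH$, and we fix these isomorphisms.

Multiply $\phi_i$ by the canonical rational section of the right side of \eqref{4.2}. We get a rational section $\phi_{i,z}$ of $K^{1-p}\otimes F^*\eta_i$, with divisor $S_i-\sum c_{i,i(\nu)}z_\nu$. Its trace is a section
$$\psi_i\in H^0\Big(C'\times\sH,\ \eta_i\big(\textstyle\sum_{i(\nu)=i}z_\nu'\big)\Big).$$
Away from the diagonals of $C^m$, let $\rho_\nu$ be the polar coefficient of $\psi_{i(\nu)}$ at $z'_\nu$. It is a section of the line bundle $\sG_\nu=(\eta_{i(\nu)}\otimes K_{C'}^{-1})_{z'_\nu}$. By \eqref{4.2}, $\sG_\nu$ is pulled back from $C^m$. Put $\sG=\bigotimes\sG_\nu$.

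Let $\lambda_\nu$ be the leading coefficient of $\phi_{i(\nu),z}$ at its double pole $z_\nu$. It is a rational section of $K_{z_\nu}^{-1}\otimes\sG_\nu$ on $C^m$, and it is invertible at $b$.

\emph{Step 2. The point $o=(b,\sO)$ is an isolated zero of $\rho=(\rho_1,\dots,\rho_m)$.} At $o$ the $\psi_i$ are nonzero constants, so $\rho(o)=0$. At a nearby zero of $\rho$, each $\psi_i$ is a nonzero regular section of $\eta_i$, so $\eta_i$ is trivial. By \eqref{4.2}, the classes of the divisors $\sum_{i(\nu)=j}z_\nu-P_j$ are killed by $\det(c_{ij})$. Near $o$ they are therefore zero. So these are the divisors of functions $h_j\in H^0(C,\sO(P_j))$.

After scaling the $h_j$, we have $\Tr(\phi_i\prod_jh_j^{-c_{ij}})=1$, that is,
$$h_i^p=\Tr\Big(\phi_i\,h_i^{p-2}\prod_{j\ne i}h_j^{-c_{ij}}\Big).$$
Choose $d_j>0$ with $\sum_jc_{ij}d_j>0$ for all $i$, and give weight $d_j$ to the coordinates of $h_j$. The equations express the $p$-th power of each coordinate as a polynomial of smaller weight. Hence they have finitely many solutions, and $o$ is isolated.

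Choose a neighbourhood $V\subset\sH$ of $o$ with the following properties. It avoids the preimages of $E_0$, of the diagonals, and of the divisors of the $\lambda_\nu$. The point $o$ is the only zero of $\rho$ in $V$. For each $j$, the subscheme $\{\rho_{j+1}=\dots=\rho_m=0\}$ of $V$ has pure dimension $j$. Let $\Gamma_j$ be the schematic closure of this subscheme, and let $\sI$ be the ideal of $\sH\setminus V$.

A local section $\gamma$ of $\omega_\sH\otimes\sG$ gives, by adjunction on $V$, a rational section $\gamma_j$ of $\omega_{\Gamma_j}\otimes\sG_1\otimes\dots\otimes\sG_j$. Choose $e$ so large that the following hold for every local section $\gamma$ of $\sI^e\omega_\sH\otimes\sG$.
\begin{itemize}
\item[(i)] For $j\ge1$, the section $\gamma_j/\rho_j$ is regular at the finitely many codimension one points of $\Gamma_j$ outside $V$.
\item[(ii)] $\gamma$ is zero at the generic points of $\sH$ outside $V$, and $\gamma/\prod\lambda_\nu$ is regular and divisible by the equation of $E_0$.
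\end{itemize}
None of these choices depends on the $n_i$.

\emph{Step 3. The residue theorem.} Let $\mathbb L=k(\prod C^{n_i})\supset\mathbb L'=k(\prod C'^{\,n_i})$. The points $w\in D$ are now independent generic points of $C$. For $w\in D_i$ we write $\psi(w')=\psi_i(w')$ and $\phi_z(w)=\phi_{i,z}(w)$.

Consider the norm $\sE=\bigotimes_i\bigotimes_{w\in D_i}(\eta_i)_{w'}$, a line bundle on $\sH\times\sC'$. By \eqref{4.2}, its pullback to $\sH\times\sC$ is
\begin{equation}\label{4.3}
\bigotimes_\nu L^{-\alpha(\nu)}_{z_\nu}\otimes L^{\alpha(\nu)}_{b_\nu},
\end{equation}
and under this identification
\begin{equation}\label{4.4}
\prod_{w\in D}\phi_z(w)=\Phi\cdot\prod_\nu Q^{-\alpha(\nu)}(z_\nu)\,Q^{\alpha(\nu)}(b_\nu).
\end{equation}
In particular $\sE$ is trivial on the fibres of $\sC'\to J'$. So $\sE$ descends to $\sH\times J'$, and the identification with \eqref{4.3} descends to $\sH\times J$. Take
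$$\gamma\in H^0\big(\sH_{k(J')},\ \sI^e\omega_\sH\otimes\sG\otimes\sE^{-1}\big).$$

For $0\le j\le m$, define an element of $\mathbb L'$ by
$$\Lambda_j=\sum_{w_1,\dots,w_j}\Res\frac{\gamma\cdot\prod_{w\ne w_1,\dots,w_j}\psi(w')}{(w_1'-z_1')\cdots(w_j'-z_j')\,\rho_{j+1}\cdots\rho_m}.$$
The sum is over distinct points $w_\nu\in D_{i(\nu)}$. The residue is the Grothendieck trace on the scheme $\Gamma_j\cap\{z'_\nu=w'_\nu,\ \nu\le j\}$ (see \cite{Ha}). This scheme is a base change of the generic fibre of $\Gamma_j\to C'^{\,j}$. So it is finite and lies in $V$, and its points are algebraic over $k(w_1',\dots,w_j')$. In particular the remaining factors $\psi(w')$ are regular on it. Since $\sG_\nu\otimes(\eta_{i(\nu)})_{w_\nu'}^{-1}$ restricts to the normal bundle of $z'_\nu=w'_\nu$, the numerator is a section of the dualizing sheaf of this scheme. Thus $\Lambda_j$ is well defined.

We claim that $\Lambda_j=\pm\Lambda_{j-1}$. Fix $w_1,\dots,w_{j-1}$. On the proper Cohen--Macaulay curve $\Gamma_j\cap\{z_\nu'=w'_\nu,\ \nu<j\}$, apply the residue theorem to
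$$\frac{\gamma_j}{\rho_j}\prod_{w\neq w_1,\dots,w_{j-1}}\psi(w').$$
The points outside $V$ and the zeros of $\rho_j$ are algebraic over $k(w'_1,\dots,w'_{j-1})$, so the product is regular at them. By (i) the former contribute nothing. The latter give the terms of $\Lambda_{j-1}$.

The other possible poles are the points where $z_\nu'=w'$, for some $\nu\ge j$ and some remaining $w\in D_{i(\nu)}$. At such a point $w$ is unique, because the points of $D$ are independent, and $\nu$ is unique, because $V$ avoids the diagonals. If $\nu>j$ there is no pole, since $\rho_\nu$ vanishes on $\Gamma_j$. If $\nu=j$, the polar part of $\psi(w')$ is $\rho_j/(w'-z_j')$, and we get the terms of $\Lambda_j$. This proves the claim, and so $\Lambda_m=\pm\Lambda_0$.

\emph{Step 4. The two ends.} The element $\Lambda_0$ is a residue on the Artinian scheme $\Gamma_0$, where $\prod\psi(w')$ is invertible. Over $k(J)$ we have $\sE^{-1}\cong\pi^*(\boxtimes L^{\alpha(\nu)})$. When the degrees are large, each $L^{\alpha(\nu)}$ is the product of a fixed line bundle of high degree and a globally generated one. By Serre vanishing, the sections $\gamma$ then restrict onto all sections over $\Gamma_0$. So we can choose $\gamma$ with $\Lambda_0\ne0$.

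Over $k(J)$, the bundle $\sG\otimes\sE^{-1}$ comes from $C^m$. Let $\pi_*\gamma$ be the image of $\gamma$ under the trace $\pi_*\omega_\sH\to K_{C^m}$, and put $A=\pi_*\gamma/\prod\lambda_\nu$. By (ii), $A$ is a regular section of $\boxtimes(K^2\otimes L^{\alpha(\nu)})$ which vanishes on $E_0$.

The term of $\Lambda_m$ indexed by $\mathbf w$ is a trace along $\sH\to C^m\to C'^{\,m}$. In it, substitute $\psi(w')=\Tr\phi_z(w)$ for each $w\notin\mathbf w$. These traces commute with the trace along $\pi$, and over $\mathbb L$ the sections $\phi_z(w)$ come from $C^m$. The projection formula gives
$$\Lambda_m=\pm\Tr\Big(\sum_{\mathbf w}(\pi_*\gamma)(\mathbf w)\prod_{w\notin\mathbf w}\phi_{\mathbf w}(w)\Big).$$
Comparing leading coefficients at $z=\mathbf w$ in \eqref{4.4}, we get
$$\prod_\nu\lambda_\nu(\mathbf w)\prod_{w\notin\mathbf w}\phi_{\mathbf w}(w)=\Phi\prod_\nu q_{w_\nu}Q^{\alpha(\nu)}(b_\nu).$$
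Hence $\Tr(R_A\Phi)=\pm\Lambda_m=\pm\Lambda_0\ne0$.
\end{proof}

\section{Zastava spaces}

Fix a $G/G_0$-bundle on $C$. Let $\Bun$ be the stack of $G$-bundles $E$ together with an identification of $E/G_0$ with this bundle. It is smooth and irreducible. Now $B=TN$ and $B^-=TN^-$ are opposite Borel subgroups of $G$, and $T_0=T\cap G_0$. The Lie algebras $\fg,\fb^-,\fn$ are taken in $G_0$. We extend the $\varpi_i$ to characters of $T$.

Let $\sA$ be a $T$-bundle which induces the fixed $G/G_0$-bundle, with all $\deg\alpha_i(\sA)\ll0$. For $(L_i)\in J$ put $\sB=\sA\otimes\prod\alpha_i^\vee(L_i)$. Then $\alpha_j(\sB)=\alpha_j(\sA)\otimes L^{\alpha_j}$, and we take the $n_i$ so that these bundles have large degree. Let $U\subset J$ be a nonempty affine open set, which we are free to shrink.

We use Drinfeld's compactification (see \cite[\S1]{BFGM}). Let $\sM^+$ be the stack of $E\in\Bun$ with nonzero maps
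$$\kappa^\lambda:\lambda(\sA)\to E(V_\lambda)$$
satisfying the Pl\"ucker relations, where $V_\lambda$ runs through the Weyl modules. Similarly, let $\sM^-$ be the stack of $E\in\Bun$ with a $T$-bundle $\sB$ of class in $U$ and Pl\"ucker data $\kappa_-^\lambda:E(V_\lambda)\to\lambda(\sB)$. The morphisms
$$[\sM^+/T_0]\to\Bun,\qquad \sM^-\to\Bun\times U$$
are representable and proper. A point of $\sM^\pm$ is a reduction to $B$ or $B^-$ together with a \emph{defect}, which is a divisor with coefficients in the positive span of the coroots. The open substack $M^\pm$ without defect is smooth and irreducible. A defect of total height $d$ moves with $d$ parameters, and by Riemann--Roch it lowers the dimension of the stack of reductions by $2d$. So the corresponding stratum has codimension $d$.

Let $\sM=\sM^+\times_\Bun\sM^-$ and $Q_i=\kappa_-^{\varpi_i}\kappa^{\varpi_i}\in H^0(L_i)$. The \emph{open zastava space} $Z^\circ\subset\sM$ is the locus where there is no defect and all $Q_i\ne0$. It is a scheme of finite type over $\sC_U=\sC\times_JU$ \cite[\S2]{BFGM}. In the Beilinson--Drinfeld Grassmannian it is the intersection of an orbit of the loop group of $N$ with an orbit of the loop group of $N^-$. Both orbits are ind-affine over $\sC_U$, so $Z^\circ$ is affine over $\sC_U$.

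Deformations in $Z^\circ$ are governed by the cokernel of $\fn_E\oplus\fb^-_E\to\fg_E$. This is a torsion sheaf of length $2\sum n_i$. Hence $Z^\circ$ is smooth of this dimension. Near a point of $D$, let $g(z)\in G_0(k[[z]])$ be the transition matrix between frames adapted to the two reductions. Since the cokernel is torsion, any first order variation of these matrices comes from a tangent vector of $Z^\circ$.

We have $Q_i=\Delta_i(g)$, where the $\Delta_i$ are now the principal minors of $G_0$. The minors $y_i=\Delta_i(g\dot s_i)$ and $y_i^-=\Delta_i(\dot s_i^{-1}g)$ are well defined modulo $Q_i$. They are sections over $D_i$ of $L_i\otimes\alpha_i(\sA)$ and $L_i\otimes\alpha_i(\sB)^{-1}$. Let $\iota_i:{\rm SL}_2\to G_0$ be the root homomorphisms. The matrices $g=\prod_i\iota_i\left(\begin{smallmatrix}Q_i&1\\-1&0\end{smallmatrix}\right)$ show that $Z^\circ\to\sC_U$ is surjective.

Let $\sC^\circ\subset\sC_U$ be the locus where $D$ is reduced. For $w\in D_i$ put
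$$\xi_w=\frac{y_i}{dQ_i}(w),\qquad \xi_w^-=\frac{y_i^-}{dQ_i}(w).$$
Near $w$ the $\Delta_j(g)$ with $j\ne i$ are units. So a change of frames brings $g$ to the form $\iota_i\left(\begin{smallmatrix}z-w&y\\-1/y&0\end{smallmatrix}\right)$, with a unique constant $y\neq0$. It follows that $Z^\circ|_{\sC^\circ}$ is the torus bundle with fibre coordinates $\xi_w$, and that
\begin{equation}\label{5.1}
\xi_w\xi_w^-=-q_w .
\end{equation}

Here $E$ is obtained from $\sA\times^TG$ by regluing at each $w$ with the root element $x_{\alpha_i}(\pm\xi_w/(z-w))$. The closure of this curve in the affine Grassmannian is a $\mathbb P^1$. Letting each $\xi_w$ range over $\mathbb P^1$, we obtain a $(\mathbb P^1)^{\sum n_i}$-bundle $\bar Z\to\sC^\circ$ with a morphism to $\sM$. At $\xi_w=0$ and $\xi_w=\infty$, one or the other reduction has defect $\alpha_i^\vee$ at $w$. Thus $\bar Z$ maps bijectively onto the locus of $\sM$ where all $Q_i\ne0$ and $D$ is reduced.

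\begin{defn}
Let $Z$ be obtained by gluing $Z^\circ$ and $\bar Z$ along $Z^\circ|_{\sC^\circ}$, and let $f:Z\to\Bun$ be the natural morphism. Put $\partial Z=Z\setminus Z^\circ$. For $x\in C$ let $H_{i,x}$ be the divisor of $Q_i(x)$. For a finite set $I\subset C$ let $H_I=\sum_{x\in I}\sum_iH_{i,x}$.
\end{defn}

\begin{lem}\label{lem:div}
$Z$ is a smooth irreducible variety. Let $\phi_i$ be any nonzero rational sections of $K^{1-p}$, and let $\Phi=\prod_i\prod_{w\in D_i}\phi_i(w)$. Then the rational section
$$\sigma(\phi)=\Phi\cdot\Big(\bigwedge_wd\log\xi_w\Big)^{1-p}$$
of $K_Z^{1-p}$ has divisor $(p-1)\partial Z+\sum_{i,x}{\rm ord}_x(\phi_i)H_{i,x}$.
\end{lem}

\begin{proof}
Both claims are clear on $\bar Z$, so consider $Z^\circ$. The relative position map $Z^\circ\times C\to[B^-\backslash G/B]$ is smooth. Hence, outside a subset of codimension two in $Z^\circ$, every $g(x)$ lies in a cell $B^-vB$ with $v$ of length at most two.

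If $v=s_i$, then $y_i$ is a unit at $x$. If $v=s_is_j$, then $y_i^-$ and $y_j$ are units at $x$. In either case these units and $\Delta_1,\dots,\Delta_\ell$ have independent differentials along $\dot vT_0$. Indeed, the nonvanishing ones restrict to a basis of the characters of $T_0$, and the vanishing ones are coordinates normal to the cell.

Choose the frames so that each $Q_i$ is a Weierstrass polynomial near each $x\in D$. For each $i$ with $Q_i(x)=0$, take the coefficients $Q_{i,a}$ of this polynomial and the coefficients $y_a$ of the above unit $y$ modulo $Q_i$. These $2\sum n_i$ functions can be varied freely, so they are local coordinates on $Z^\circ$. In particular $Z^\circ|_{\sC^\circ}$ is dense. Moreover, two Vandermonde factors cancel to give
$$\bigwedge_w dw\wedge dy(w)=\pm\bigwedge_adQ_{i,a}\wedge dy_a ,$$
where $w$ runs through the roots of $Q_i$ near $x$. By \eqref{5.1}, $d\log y(w)\equiv\pm d\log\xi_w$ modulo forms from $\sC$. So $\bigwedge dw\wedge d\log\xi_w$ generates $K_Z$ at these points, and the formula follows.
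\end{proof}

\begin{prop}\label{prop:split}
Let $p$ be good, let $I\subset C$ be finite, and let $x_0\in C\setminus I$. Put $H_0=H_{\{x_0\}}$. For suitable $\sA$, $(n_i)$ and $U$, the following hold.
\begin{itemize}
\item[(1)] $Z$ has a splitting which vanishes on $(p-1)(H_I+H_0)$.
\item[(2)] $Z\setminus H_0$ has a splitting which vanishes on $(p-1)(H_I+\partial Z)$.
\item[(3)] $Z^\circ\setminus H_0$ is smooth and affine.
\end{itemize}
\end{prop}

\begin{proof}
The locus of $\sC_U$ where $x_0\notin D$ is affine, which gives (3). On the affine curve $C\setminus\{x_0\}$ there is a splitting which vanishes on $(p-1)I$. Taking it for every $\phi_i$ in Lemma \ref{lem:div} gives (2).

For (1), take a Bethe datum for $S=I\cup\{x_0\}$. If $\sA$ is negative enough, there is a section $a$ of $\boxtimes_\nu(K\otimes\alpha(\nu)(\sA)^{-1})$ on $C^m$ which vanishes on the diagonals and satisfies $\bar a(b)\neq0$. Here $\bar a$ is the sum of the translates of $a$ under the permutations that preserve $\nu\mapsto i(\nu)$. Let $E_0$ be the sum of $\dv\bar a$ and the diagonals. Choose $(n_i)$ and $A$ by Proposition \ref{prop:trace}. Then $A=\bar a\,a^-$, where $a^-$ is a section of $\boxtimes_\nu(K\otimes\alpha(\nu)(\sB))$ which vanishes on the diagonals. Shrink $U$ so that $a^-$ and the trivializations used in \eqref{4.1} are defined over $U$. Put
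$$\theta=\sum_{\mathbf w}a(\mathbf w)\prod_\nu\xi_{w_\nu},\qquad\theta^-=\sum_{\mathbf w}a^-(\mathbf w)\prod_\nu\xi^-_{w_\nu}.$$

Since $a$ vanishes on the diagonals, the sum for $\theta$ does not change if we allow repetitions in $\mathbf w$. So $\theta$ is a polynomial in functions of the form
$$\sum_{w\in D_i}u(w)\xi_w=\Res_{D_i}\frac{u\,y_i}{Q_i},\qquad u\in H^0(K\otimes\alpha_i(\sA)^{-1}),$$
and these are regular on $Z^\circ$. In the same way, $\theta^-$ is a regular section on $Z^\circ$ of a line bundle coming from $\sC_U$. By \eqref{5.1}, each $\xi_w$ occurs in $\theta\theta^-$ only with exponents $-1,0,1$. So $\theta\theta^-$ has at most simple poles on $\partial Z$. By Lemma \ref{lem:div} and Definition \ref{defn:bethe}, the section
$$\sigma=\theta\,\theta^-\prod_\nu Q^{\alpha(\nu)}(b_\nu)\cdot\sigma(\phi)$$
of $K_Z^{1-p}$ is regular and vanishes on $(p-1)H_S$.

The trace along the torus fibres keeps only the term of degree zero in all the $\xi_w$. By \eqref{5.1} and \eqref{4.1},
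$$\Tr\sigma=\pm\Tr(R_A\Phi)\ne0 .$$
This is a rational function on $\sC'_U$ whose pullback to $Z'$ is regular. Since $Z\to\sC_U$ is surjective, the function is regular on $\sC_U'$, and so it comes from $U'$. Shrink $U$ until it is a unit, and divide $\sigma$ by it.
\end{proof}

It remains to compare $Z$ with $\Bun$.

\begin{lem}\label{lem:conn}
The morphisms $M^+\to\Bun$ and $M^-\to\Bun\times U$ are dominant, with geometrically integral generic fibres.
\end{lem}

\begin{proof}
It is enough to treat $M^+$. For $M^-$ one applies the same argument to $B^-$ over the geometric generic point of $U$.

Let $M^1\subset M^+$ be the open substack where $H^1((\fg/\fn)_E(-2x))=0$ for all $x\in C$. The bundle $(\fg/\fn)_E$ contains the direct sum of extensions
$$0\to\sO\to F_i\to\alpha_i(\sA)^{-1}\to0,$$
and the quotient is filtered by line bundles of large degree. The extension classes can be prescribed at will. We may take each $F_i$ to be a sum of two line bundles of large degree, so $M^1\ne\emptyset$.

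The morphism $M^1\to\Bun$ is smooth. On its fibres, taking the first jet of the reduction at any point $x$ is a smooth map. As $\prod\Delta_i$ is reduced, vanishing of $\prod\Delta_i(g)$ to order two at $x$ is a condition of codimension two. So the pairs of reductions for which $\prod\Delta_i(g)$ has only simple zeros are dense in each fibre of $M^1\times_\Bun M^1$. Here we regard the second reduction as a reduction to $B^-$, by means of the longest element of the Weyl group.

By the normal form for $g$ given above, all such pairs form a torus bundle over an open subset of a vector space $\bigoplus H^0(L_i)$. Hence $M^1\times_\Bun M^1$ is irreducible, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:retr}
The map $\sO_\Bun\to f_*\sO_Z$ splits.
\end{prop}

\begin{proof}
Let $\sZ$ be the normalization of the closure of $Z^\circ$ in $\sM$. By Zariski's main theorem, $Z$ is open in $\sZ$. The morphism $[\sZ/T_0]\to\Bun\times U$ is proper, and by Lemma \ref{lem:conn} its generic fibre is geometrically integral. So the $T_0$-invariant part of the direct image of $\sO_\sZ$ is $\sO_{\Bun\times U}$. Projecting onto the invariants and evaluating at a point of $U$, we obtain a retraction onto $\sO_\Bun$.

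Since $\Bun$ is smooth, it now suffices to show that $\sZ\setminus Z$ has codimension at least two over an open substack of $\Bun$ whose complement has codimension at least two.

The stacks $M^\pm$ are irreducible and dominate $\Bun$, and the other strata of $\sM^\pm$ have smaller dimension. So, outside a closed substack of codimension at least two in $\Bun$, no fibre of $\sM^\pm$ has dimension larger than the generic one. Over this open substack, the locus of $\sM$ where one of the defects has height at least two has codimension at least two.

Suppose that both defects have height at most one. Then we have $H^1((\fg/\fb^-)_E(-x_1-x_2))=0$ for any two points $x_1,x_2$. So these strata of $\sM^-$ are smooth over $\Bun$, and the $B^-$-reduction can be moved freely at $x_1$ and $x_2$. Hence the locus where both defects are nonzero has codimension two, and the locus where some $Q_i=0$ has codimension at least two. Finally, a stratum with a single simple defect and all $Q_i\ne0$ is a family over $C$ of open zastava spaces. Its general points have reduced $D$, so they lie in $\bar Z$.
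\end{proof}

\section{Moduli spaces of parabolic bundles and generalized parabolic sheaves}

In this section the smooth projective curve $C$ may be disconnected. Let $I\subset C$ be a finite set and let $Y$ be a $G^I$-variety. We write $\Bun^Y$ for the stack of pairs $(E,y)$, with $E\in\Bun$ and
$$y\in\Big(\prod_{x\in I}E_x\Big)\times^{G^I}Y .$$

\begin{thm}\label{thm:main}
Let $G$ be as in Notation \ref{nota:G}, let $p$ be good for $G$, and let $Y$ be admissible. Let $\sX\subset\Bun^Y$ be a nonempty open substack, and let $\psi:\sX\to M$ be a morphism to a variety such that $\psi_*\sO_\sX=\sO_M$. Then $M$ is globally $F$-regular.
\end{thm}

\begin{proof}
Take $Z$ as in Proposition \ref{prop:split}. If $C$ is disconnected, take the product of these varieties over the components; Proposition \ref{prop:split} and Proposition \ref{prop:retr} pass to products. Let $Z^Y=Z\times_\Bun\Bun^Y$, a fibre bundle over $Z$ with fibre $Y$.

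Let $\lambda=(p-1)\sum\varpi_i$. The pairing of $\kappa_-^\lambda(x)$ and $\kappa^\lambda(x)$ is $\prod_iQ_i(x)^{p-1}$. By Lemma \ref{lem:St},
$$\tau\Big(\bigotimes_{x\in I}\kappa_-^\lambda(x)\otimes\kappa^\lambda(x)\Big)\Big/\prod_{x\in I}\prod_iQ_i(x)^{p-1}$$
is a rational section of $K_{Z^Y/Z}^{1-p}$ with relative trace $1$, and its poles are bounded by $(p-1)H_I$. Multiply it by the splittings of Proposition \ref{prop:split}. We get a splitting of $Z^Y$ which vanishes over $H_0$, and a splitting of $Z^Y|_{Z\setminus H_0}$ which vanishes over $\partial Z$.

Over the affine variety $Z^\circ\setminus H_0$ the torsors $E_x$ reduce to $N$, so they are trivial. The part of $Z^Y$ over it is thus $(Z^\circ\setminus H_0)\times Y$, which is globally $F$-regular by Lemma \ref{lem:gfr}(2). Two applications of Lemma \ref{lem:gfr}(1) show that $Z^Y$ is globally $F$-regular.

Let $X\subset Z^Y$ be the preimage of $\sX$. By Proposition \ref{prop:retr} and flat base change, $\sO_\sX$ is a direct summand of the direct image of $\sO_X$. Applying $\psi_*$, we see that the same holds for $\sO_M$. The variety $M$ is normal because $\sX$ is. Lemma \ref{lem:gfr}(3) finishes the proof.
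\end{proof}

We refer to \cite{GLSS,HS} for the construction of the moduli spaces $M_{G,\omega}$ in positive characteristic. As in \cite{SZ1}, $\sU^L_{C,\omega}$ is the GIT quotient of the parameter space of semistable parabolic bundles of rank $r\ge2$ and determinant $L$.

\begin{thm}\label{thm:G}
If $G$ is simple and simply connected and $p$ is good for $G$, then $M_{G,\omega}$ is globally $F$-regular. The moduli space $\sU^L_{C,\omega}$ is globally $F$-regular for every $p$.
\end{thm}

\begin{proof}
Let $Y$ be the product of the flag varieties prescribed by $\omega$, and let $\sX$ be the semistable locus. In the second case take $G={\rm GL}_r$. The structure sheaf of the moduli space is the sheaf of invariant functions, that is, $\psi_*\sO_\sX$. So Theorem \ref{thm:main} applies.
\end{proof}

Finally, let $x_1,x_2\in C$ be two points which are not parabolic points. Either $C$ is connected, or it has two components, each containing one $x_j$. A GPS is a pair $(E,Q)$, where $E$ is a parabolic sheaf of rank $r$ which is locally free outside $\{x_1,x_2\}$, and $Q$ is an $r$-dimensional quotient of $E_{x_1}\oplus E_{x_2}$. Semistability is defined in \cite[Definitions 3.8 and 3.17]{SZ1}. It implies that the torsion of $E$ injects into $Q$. Apart from ranks and parabolic terms, it involves a subsheaf $E_1\subset E$ only through
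\begin{equation}\label{6.1}
\chi(E_1)-\dim Q^{E_1}=\chi\big(E_1\cap\ker(E\to Q)\big),
\end{equation}
where $Q^{E_1}$ is the image of $E_1$ in $Q$.

Let $\sR$ be the parameter space of semistable GPS with determinant $L$ (see \cite[\S3]{SZ1}, and \cite[\S3]{SZ2} for positive characteristic), and let $\sR_F$ be its locally free locus. We take $\sR$ with its structure of normal variety, that is, as the normalization of the closure of $\sR_F$. In the setting of \cite{SZ1} this changes nothing. Let $\psi:\sR\to\sP^L_\omega$ be the GIT quotient.

\begin{thm}\label{thm:GPS}
The moduli space $\sP^L_\omega$ is globally $F$-regular for every $p$.
\end{thm}

\begin{proof}
Let $G={\rm GL}_r$, and let $Y$ be the product of ${\rm Grass}_r(k^r\oplus k^r)$ with the flag varieties of $\omega$. Let $\sX\subset\Bun^Y$ be the stack of locally free semistable GPS. By Theorem \ref{thm:main}, it suffices to prove the following: if $V\subset\sP^L_\omega$ is open, every invariant regular function $h$ on $\psi^{-1}(V)\cap\sR_F$ is regular on $\psi^{-1}(V)$.

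Suppose not. Since $\sR$ is normal, $h$ has a pole along some $k[[t]]$-point of $\psi^{-1}(V)$ whose generic point lies in $\sR_F$. Let $(E,Q)$ be the corresponding family. The double dual $\widetilde E=E^{\vee\vee}$ is locally free, with the same determinant. Let $\widetilde Q$ be the image of $\widetilde E_{x_1}\oplus\widetilde E_{x_2}$ in $Q[1/t]$.

The map $\widetilde E/E\to\widetilde Q/Q$ is a surjection of modules of finite length. The kernel of $t$ on $\widetilde E/E$ is the torsion of the closed fibre of $E$, and this injects into $Q/tQ$. So the map is bijective, and
$$\ker(E\to Q)=\ker(\widetilde E\to\widetilde Q).$$
These kernels commute with restriction to the closed fibre. By \eqref{6.1}, the closed fibre of $(\widetilde E,\widetilde Q)$ is semistable. We have obtained a $k[[t]]$-point of $\sX$ with the same generic fibre as $(E,Q)$. It maps into $V$, because $\sP^L_\omega$ is separated. So $h$ has no pole along it, which is a contradiction.
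\end{proof}

\end{document}
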